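# Birational classification of moduli spaces of parabolic bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider parabolic bundles with fixed determinant on a very general curve of genus $g$, and let $h$ be the greatest common divisor of the rank, the degree and the multiplicities. The exponent of a prime $p$ in $h$ is shown to be a stable birational invariant of the moduli space whenever $g\ge\max(15,3p+2)$. If such a prime divides $h$, the moduli space is not retract rational. For $g\ge\max(15,3r+2)$, the moduli spaces of rank at most $r$ are classified birationally by their dimension and $h$, and they are rational exactly when $h=1$.

## 1. Introduction

Fix a smooth projective complex curve $X$ of genus $g\ge2$ and a line bundle $L$ of degree $d$ on it. Write $\mathcal M_{r,L}$ for the moduli space of semistable bundles of rank $r$ and determinant $L$, and $\mathcal M_{\alpha,L}$ for its analogue for parabolic bundles with weights $\alpha$. Let $h$ be the greatest common divisor of $r$, $d$ and all the multiplicities of the flags.

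**Problem 1.1.** *Classify the spaces $\mathcal M_{\alpha,L}$ birationally. Which of them are rational?*

Building on Newstead [N], Boden and Yokogawa proved that $\mathcal M_{\alpha,L}$ is rational when some multiplicity equals one [BY, Theorem 6.2]. They also recorded the conjecture that $\mathcal M_{r,L}$ is always rational. King and Schofield [KS] proved it for coprime rank and degree. Hoffmann [H] extended their method to show that
$$\mathcal M_{\alpha,L}\ \text{ is birational to }\ \mathcal M_{h,\mathcal O}\times\mathbb P^n\ \text{ for some } n.\tag{1}$$
In particular $\mathcal M_{\alpha,L}$ is rational if $h=1$. These papers leave open whether $h$ can be lowered further. In genus two it sometimes can, since there $\mathcal M_{2,\mathcal O}=\mathbb P^3$ [NR].

We prove that (1) is optimal on a very general curve of large genus. By Theorem 6.2, *the exponent of $p$ in $h$ is a stable birational invariant as soon as $g\ge\max(15,3p+2)$.* The bound involves neither the rank nor the exponent. Thus, from genus 15 on, rationality fails whenever $h$ is divisible by 2 or 3 (Corollary 6.3). For $g\ge\max(15,3r+2)$ we obtain a complete answer to Problem 1.1 in ranks at most $r$ (Corollary 6.4).

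The proof studies points of the moduli space over a $p$-adic field. After $X$ is degenerated to a curve with supersingular tails, a point with a wildly ramified Brauer class determines a 2-form and several functions in characteristic $p$. We show that these cannot vary along a rational curve.

Notation is fixed in §2, and §3 treats families of parabolic bundles over non-closed fields. The rigidity theorem in characteristic $p$ is proved in §4, and the passage to characteristic $p$ is made in §5. The main results are in §6.

Several ideas come from elsewhere. Obstructing rational curves by differential forms in characteristic $p$ is due to Kollár [K1], and the specialization of chains of rational curves follows [K2]. Attaching forms to wild Brauer classes goes back to Bloch and Kato [BK, Ka]. The description of bundles by divisors is related to that of Bolognesi and Brivio [BB].

## 2. Notation

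The stable locus $\mathcal M^s$ of $\mathcal M=\mathcal M_{\alpha,L}$ is nonempty, smooth and irreducible. The parabolic points and weights are arbitrary, and there may be no parabolic points. We call $X$ *very general* if its moduli point lies in no proper subvariety defined over $\mathbb Q$.

Fix a prime $p$, a power $q=p^e>1$, and $g\ge\max(15,3p+2)$. Write $g=s_1+\dots+s_\ell$ as follows.

- If $p=2$, one part is 3, five parts are 2, and the rest are 1.
- If $p$ is odd, $\max(7,p+2)$ parts are 2, and the rest are 1.

Then
$$\ell\ge\max(8,2p),\qquad(\ell-2)(p^2-1)>g+2.\tag{2}$$

Let $\beta$ be a Brauer class over a field $F$. A divisor on a smooth projective $F$-curve is *admissible* if its multiplicity at each closed point is divisible by the index of $\beta$ there. An effective divisor is admissible exactly when it is a sum of norms $N_{F'/F}Q$, where $F'$ splits $\beta$ and $Q$ is an $F'$-point. A nonzero function is admissible if its divisor is.

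Put $k=\overline{\mathbb F}_p$. For forms in characteristic $p$, we write $\theta\sim\theta'$ if $\theta-\theta'$ is exact. The inverse Cartier operator $C^{-1}$ takes forms to closed forms modulo exact ones. It is $p$-linear and fixes products of logarithmic differentials. For absolute forms on a finitely generated field over $k$, it is bijective.

Let $U$ be a variety over an algebraically closed field, and let $F$ be an extension field. Two points of $U(F)$ are *linked* if they are the values at $0$ and $\infty$ of a rational map $\mathbb P^1_F\dashrightarrow U$. For $u\in U(F)$, let $\operatorname{td}(u)$ be the transcendence degree of its field of definition over the ground field.

## 3. Twisted families of parabolic bundles

In this section the ground field is algebraically closed of characteristic zero, $F$ is an extension, and $X$ is any curve of genus $g_X\ge2$. Fix a point $o\in X$.

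Let $A$ be a central simple $F$-algebra. An *$A$-bundle* is a locally free right $A\otimes\mathcal O_X$-module. Over $\bar F$ we have $A=\operatorname{End}V$, and the module is $\mathcal Hom(V,E)$ for a vector bundle $E$. Rank, determinant, flags and stability refer to $E$.

The stack of quasi-parabolic $A$-bundles with determinant $L$ is a twisted form of the usual stack, so it is smooth and geometrically irreducible. A stable object defines a point of $\mathcal M^s(F)$.

Conversely, scalar automorphisms of $E$ act trivially on $\mathcal B=\operatorname{End}E_o$ and on $\mathcal Hom(E_o,E)$. These therefore descend to an Azumaya algebra on $\mathcal M^s$ and a $\mathcal B$-bundle on $\mathcal M^s\times X$. At a point defined by an $A$-bundle, the class of $\mathcal B$ is $[A]$.

At every point, *the index of $\mathcal B$ divides $h$*. Indeed, the fibre at $o$, the graded pieces of the flags, and the sections of a large twist are $\mathcal B$-modules. Their reduced dimensions are $r$, the multiplicities, and an integer congruent to $d$ modulo $r$.

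At a closed point of $X_F$, the orders of the reduced norms from $A\otimes F(X)$ are exactly the multiples of the local index. This has two consequences.

- The determinant of a rational $A$-basis of an $A$-bundle has admissible divisor.
- For an admissible function $f$, there is an $A$-bundle $\mathcal I_f\subset A\otimes F(X)$ with trivial determinant, in which the basis $1$ has determinant $f$.

**Proposition 3.1.** *Let $U\subset\mathcal M^s\times\mathbb A^m$ be open. If $\mathcal B$ has index $n$ at $u\in U(F)$, then $u$ is linked in $U$ to a point $u'$ with $\operatorname{td}(u')\le(g_X+2)n^2$.*

*Proof.* By Morita equivalence, $u$ comes from an $A$-bundle $\mathcal P$, where $A$ is a division algebra of degree $n$. General sections of a large twist give an exact sequence of $A$-bundles
$$0\to(A\otimes\mathcal O(-ao))^{r/n-1}\to\mathcal P\to\mathcal P_1\to0.$$
Here $\mathcal P_1$ has rank $n$ and degree divisible by $n$. By Riemann–Roch it has a nonzero map to $A\otimes\mathcal O(bo)$, where $b$ is chosen so that the degrees differ by $ng_X$. This map is injective because $A\otimes F(X)$ is a division algebra. Thus $\mathcal P_1$ is a point of a twisted Quot scheme of dimension $n^2g_X$.

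Two generators of $A$ show that it descends to a field of transcendence degree at most $2n^2$. Hence $A$ and $\mathcal P_1$ descend to a field $F'$ of transcendence degree at most $(g_X+2)n^2$.

Extensions as above, together with flags and a point of $\mathbb A^m$, are parametrized by the product of an affine space and varieties of flags of free $A$-modules. Translates of the big cells cover this product by affine spaces defined over $F'$. In one of them, join the point giving $u$ by a line to a general $F'$-point. ∎

## 4. The rigidity theorem

In this section $F$ is a finitely generated field over $k$.

**Definition 4.1.** A *system* over $F$ consists of a nonzero exact form $\omega\in\Omega^2_F$ and elements $N_1,\dots,N_\ell\in F$ with the following properties, where $F'=F^q(N_1,N_2)$.

1. We have $dN_1\wedge dN_2\ne0$, all $N_i$ lie in $F'$, and $\omega\in F'\,dN_1\wedge dN_2$.
2. For each $i$, with $s=s_i$ and $N=N_i$, there are $Y_j\in F'$, $j\in\mathbb Z/s$, such that
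$$Y_{s-1}=N+N^{p^s},\qquad C^{-1}(Y_j\omega)\sim Y_{j+1}\omega.\tag{3}$$

It is convenient to take $q$-th roots. Put
$$x_i=N_i^{1/q},\qquad\Lambda=F(x_1,x_2),\qquad\Lambda_1=F\Lambda^p,$$
so that $[\Lambda:F]=q^2$ and $[\Lambda:\Lambda_1]=p^2$. If $\omega=\phi^q\,dN_1\wedge dN_2$, put $\eta=\phi\,dx_1\wedge dx_2\in\Omega^2_{\Lambda/F}$.

The relation $C^{-1}(a\,dx_1\wedge dx_2)\sim b\,dx_1\wedge dx_2$ says that $a^p$ is the coefficient of $(x_1x_2)^{p-1}$ in the expansion of $b$ over $\Lambda_1$. Its $q$-th power is the corresponding relation in $\Omega_F^2$. So $\eta$ is exact, and (3) holds for $\eta$, $x_i$ and $y_j=Y_j^{1/q}$.

Let $B=\{b\in\Lambda: b\eta\sim0\}$. It is a $\Lambda_1$-hyperplane containing $\Lambda_1$. A $k$-derivation $\partial$ of $\Lambda$ which preserves $F$ acts on relative forms by the Lie derivative. Write $\partial\eta=\psi\eta$, and define the $F$-linear map
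$$\Psi(\partial)=(\psi,\partial x_1,\dots,\partial x_\ell).$$
By (3), $x_i\eta$ is the sum of an exact form and a form $a^p\,d\log x_1\wedge d\log x_2$. Both have exact Lie derivatives. So $\Psi$ takes values in
$$H=\{(\psi,\xi_1,\dots,\xi_\ell):\psi\in B,\ \xi_i+x_i\psi\in B\}.$$

Call the system *free* if $\Psi$ maps onto $H$, and no nonzero $F$-derivation of $\Lambda$ sends all the $x_i$ into $\Lambda_1$. Freeness persists under finite separable extension of $F$.

**Lemma 4.2.** *Suppose that the system is free, that $k\subset F_0\subset F$, and that $[F_0(x_1,\dots,x_\ell):F_0]\le q^2$. Then $\operatorname{trdeg}_kF_0\ge(\ell-2)(p^2-1)q^2/p^2$.*

*Proof.* Each $x_i$ is a polynomial in $x_1,x_2$ over $F_0$. So for derivations with $\psi=\partial x_1=\partial x_2=0$, the vector $(\partial x_3,\dots,\partial x_\ell)$ depends linearly on $\partial|_{F_0}$. By freeness it ranges over $B^{\ell-2}$, whose dimension over $F$ is the stated number. ∎

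**Theorem 4.3.** *Let $\kappa$ be finitely generated over $k$. Suppose that a system over $\kappa(t)$ is regular at $t=0$ and restricts there to a free system over $\kappa$. Then it is constant: $N_i\in\kappa$ and $\omega\in\Omega^2_\kappa$.*

The proof compares two estimates for the degree of a vector bundle. We first isolate the arithmetic. For an integer $z$, put $n=n_s(z)=\lfloor z/(p^s+1)\rfloor$ if $z\ge0$, and $n=n_s(z)=z$ if $z<0$. Define functions of two types:

| | $a(z)$ | $b_s(z)$ |
|---|---|---|
| I | $(p-1)z+\lceil z/p\rceil$ | $z-\lceil(z-n)/p\rceil-pn+\lfloor n/p\rfloor$ |
| II | $(p^2-p+1)z+1$ | $(p-1)z-(p^2-2)n$ |

**Lemma 4.4.** *We have $\sum_ib_{s_i}(z)>a(z)$ for $z\ne0,1$ in type I, and for $z\ne0$ in type II.*

*Proof.* For $z<0$ we have $a<0\le b_s$. For $z>0$ we have $b_1\ge0$, so parts equal to 1 may be discarded at will.

*Case $p=2$.* In type II, $2b_1+5b_2+b_3\ge40z/9>3z+1$. In type I we have $b_s\ge z/2-n-1$. The same sum is then at least $20z/9-8$, which exceeds $(3z+1)/2\ge a$ for $z\ge12$. The remaining values are these:

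| $z$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 |
|---|---|---|---|---|---|---|---|---|---|---|
| $2b_1+5b_2+b_3$ | 8 | 6 | 12 | 9 | 10 | 15 | 18 | 20 | 20 | 23 |
| $a$ | 3 | 5 | 6 | 8 | 9 | 11 | 12 | 14 | 15 | 17 |

*Case $p$ odd.* Put $m=\max(7,p+2)$ and $n=n_2(z)$. In type II, the inequality $mb_2>a$ reads $7z>49n+1$ for $p=3$, and $(2p-3)z>(p+2)(p^2-2)n+1$ otherwise. Both follow from $z\ge\max(1,(p^2+1)n)$.

In type I with $2\le z\le p$, each $b_s$ equals $z-1$, and $\ell\ge2p$ suffices. For $z>p$, bounding the ceilings shows that $mb_2>a$ whenever
$$m(p-1)\bigl(z-1-(p+1)n\bigr)>(p^2-p+1)z+p-1.$$
For $p\ge7$ this holds at $z=p+1$ and at $z=(p^2+1)n$, $n\ge1$, hence always. For $p=3$ it fails only at $z=10$, where $7b_2=28>24=a$. For $p=5$ it fails only at $z=26,27,28,52$. There $7b_2+3b_1$ equals $115,118,128,236$, while $a$ equals $110,114,118,219$. ∎

*Proof of Theorem 4.3.* Put $F=\kappa(t)$ and $S=\mathbb P^1_\kappa$.

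The ring $\mathcal O_{S,0}[x_1,x_2]$ is a discrete valuation ring with uniformizer $t$, and it contains $\phi$ and the $x_i$. Since $dN_1,dN_2,dt$ are independent at $0$, every derivation occurring for the special system lifts to one which kills $t$. Both conditions for freeness say that a matrix has maximal rank. So the system over $F$ is free.

*Step 1: global invariants.* Let $\pi:\Gamma\to S$ and $\pi_1:\Gamma_1\to S$ be the normalizations in $\Lambda$ and $\Lambda_1$. Degrees are taken over $\kappa$. Tangent sheaves are taken over $k$, so $T_S$ is the sum of $\mathcal O(2)$ and a trivial bundle.

At a closed point $P\in\Gamma$ over $P_1\in\Gamma_1$, the ring $\mathcal O_P$ has a basis $u^iw^j$, $0\le i,j<p$, over $\mathcal O_{P_1}$. There are two possibilities.

- *Type I.* The ramification index is $p$, $u$ is a uniformizer, and $w$ generates the residue extension.
- *Type II.* The ramification index is 1, and $u,w$ generate the residue extension.

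Hence $\Omega_{\Gamma/\Gamma_1}$ is locally free of rank two. Its dual $\mathcal F$ is the sheaf of $\mathcal O_S$-derivations. Put
$$\mu=\deg\mathcal F,\qquad\delta=-\deg\pi_*\mathcal O,\qquad\delta_1=-\deg\pi_{1*}\mathcal O.$$
Then $\delta_1\ge0$, because a line bundle of negative degree on $\Gamma_1$ has no sections.

The $q$-th power map $\Lambda\to F$ defines a finite morphism $\varphi:S\to\Gamma$. Its differential induces $\varphi^*\mathcal F^\vee\to\Omega_S$, which is injective since $dN_1\wedge dN_2\neq0$. Therefore $\mu\ge0$.

By duality, the relative dualizing sheaves of $\pi$ and $\pi_1$ have degrees $2\delta$ and $2\delta_1$. That of $\Gamma\to\Gamma_1$ is $(\det\mathcal F)^{p-1}$, by the canonical bundle formula for a foliation [E]. So
$$\delta=p^2\delta_1+(p-1)\mu/2.\tag{4}$$

*Step 2: local estimates.* At $P$, put $\theta=d\log u\wedge d\log w$, $z=\operatorname{ord}_P(\eta/\theta)$ and $d_P=\deg P_1$. Let $\Sigma$ be the set of zeros and poles of $\eta$ as a section of $\det\mathcal F^\vee$. It consists of the points of type I with $z\ne1$ and those of type II with $z\ne0$. All sums below run over $\Sigma$. We have
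$$-\mu=\sum\nolimits_{\rm I}p(z-1)d_P+\sum\nolimits_{\rm II}p^2z\,d_P.\tag{5}$$

The form $u^iw^j\theta$ is exact unless $i=j=0$. So $C^{-1}(a\theta)\sim b\theta$ says that $a^p$ is the constant coefficient of $b$, and this implies $p\operatorname{ord}a\ge\operatorname{ord}b$.

Apply this around the cycle (3), with $x=x_i$ and $y=x+x^{p^s}$. We get $z+\operatorname{ord}y\ge0$. Since $y\eta\sim x\eta$, we also get
$$p^s(z+\operatorname{ord}y)\ge z+\operatorname{ord}x.$$
If $x$ has a pole of order $n$, the second inequality gives $z\ge(p^s+1)n$. If $z<0$, the first shows that $x$ agrees to order $-z$ with a root of $c+c^{p^s}=0$. In all cases
$$x_i\in k+\mathfrak m_P^{-n_{s_i}(z)}.\tag{6}$$
In particular $x_i$ is regular outside $\Sigma$. Put $W_i=\sum n_{s_i}(z)P$.

*Step 3: a lower bound.* Let $\mathcal Q$ be the cokernel of $T_\Gamma\to\pi^*T_S$. The kernel of this map is $\mathcal F$, so $\mathcal Q$ has rank two and degree $\mu+2\delta$. Let $\mathcal G$ be the kernel of $T_S\to\pi_*\mathcal Q$. Generically it consists of the derivations killing $N_1$ and $N_2$, so $T_S/\mathcal G$ has rank two.

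The torsion of $T_S/\mathcal G$ embeds in that of $\pi_*\mathcal Q$. Its locally free quotient has nonnegative degree and pulls back to the locally free quotient of $\mathcal Q$. Hence $\deg(T_S/\mathcal G)\le\mu+2\delta$. As $T_S$ is globally generated, every quotient of $\mathcal G$ has degree at least $-\mu-2\delta$.

Let $\mathcal T$ be the sheaf on $S$ of derivations of $\mathcal O_\Gamma$ preserving $\mathcal O_S$. There is an exact sequence
$$0\to\pi_*\mathcal F\to\mathcal T\to\mathcal G\to0.$$
By freeness, $\pi_*\mathcal F$ injects into $H/(0\oplus\Lambda_1^\ell)$ under $\Psi$. Its degree is $\mu-2\delta$, so the image of $\mathcal T$ in this quotient has degree at least $-4\delta$.

Let $\mathcal T'\subset\mathcal T$ consist of the derivations preserving $\mathfrak m_P$ for all $P\in\Sigma$. Its colength at $P$ is at most $pd_P$ in type I. It is at most $d_P$ in type II, where a uniformizer lies in $\Lambda_1$, a field preserved by $\mathcal T$. By (5), the image $\mathcal E$ of $\mathcal T'$ satisfies
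$$\deg\mathcal E\ge-4\delta-\mu-\sum\nolimits_{\rm I}pz\,d_P-\sum\nolimits_{\rm II}(p^2z+1)d_P.\tag{7}$$

*Step 4: an upper bound.* For $W=\sum nP$, let $\mathcal B(W)$ be the sheaf on $S$ of sections of $\mathcal O_\Gamma(W)$ lying in $B$. It is the kernel of multiplication by $\eta$, viewed as a map to the line bundle
$$\mathcal H=\Omega^2_{\Gamma/\Gamma_1}/d\Omega^1_{\Gamma/\Gamma_1}$$
on $\Gamma_1$. By the Cartier isomorphism, $\mathcal H$ pulls back to $(\det\mathcal F)^{-p}$, so $\deg\mathcal H=-\mu/p$. The image vanishes at $P_1$ to order $\lceil(z-n)/p\rceil-1$ in type I and $z-n$ in type II. Using (5), we obtain
$$\deg\mathcal B(W)=\delta_1-\delta+\sum\nolimits_{\rm I}\Bigl(pn-z+\Bigl\lceil\frac{z-n}p\Bigr\rceil\Bigr)d_P+\sum\nolimits_{\rm II}\bigl((p^2-1)n-(p-1)z\bigr)d_P.$$
The subsheaf $\mathcal B_1(W)$ of sections lying in $\Lambda_1$ has degree
$$-\delta_1+\sum\nolimits_{\rm I}\lfloor n/p\rfloor d_P+\sum\nolimits_{\rm II}n\,d_P.$$

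For a section $\partial$ of $\mathcal T'$, the function $\psi$ is regular, and $\partial x_i$ is a section of $\mathcal O(W_i)$ by (6). So $\psi$ maps $\mathcal E$ to $\mathcal B(0)$, with kernel contained in $\bigoplus_i\mathcal B(W_i)/\mathcal B_1(W_i)$. By freeness, the image and the kernel have full rank in these bundles. Thus
$$\deg\mathcal E\le\deg\mathcal B(0)+\sum_i\deg\bigl(\mathcal B(W_i)/\mathcal B_1(W_i)\bigr).$$
Combining this with (7) and (4) gives
$$0\le\bigl(3p^2+1-\ell(p^2-2)\bigr)\delta_1+\Bigl(1-\frac{(\ell-3)(p-1)}2\Bigr)\mu+\sum_{P\in\Sigma}\Bigl(a(z)-\sum_ib_{s_i}(z)\Bigr)d_P.$$

The first two coefficients are negative, since $\ell\ge8$. By Lemma 4.4, each term of the last sum is negative, except at points of type I with $z=0$, where it vanishes. So $\mu=0$ and only those points occur. Now (5) shows that $\Sigma$ is empty.

Therefore $\eta$ and the $x_i$ are regular on $\Gamma$. It follows that $\omega$ and the $N_i$ are regular on $\mathbb P^1_\kappa$, and hence constant. ∎

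## 5. Reduction to characteristic $p$

Let $\mathfrak o$ be the ring of integers of $\mathbb C_p$, with $v(p)=1$. Choose elements of $\mathfrak o$, with compatible $p$-power roots, such that
$$\varpi^{2p}=p,\qquad\lambda=-p\varpi^{1-p},\qquad\hbar^{\,q-q/p}=\lambda,\qquad\rho^{\,p^s+1}=\hbar.$$
Here $\rho$ depends on $s\in\{1,2,3\}$. We have
$$v(\rho^q)<v(\lambda)=\frac{p+1}{2p}<1,\qquad v(\hbar^q)=\frac{p+1}{2(p-1)}\le\frac32.$$

A *Gauss field* is a finite unramified extension $K$ of the completion of $\mathbb C_p(T_1,\dots,T_n)$ for the Gauss valuation. Write $O$, $\mathfrak m$ and $\kappa$ for its valuation ring, maximal ideal and residue field. Its value group is $\mathbb Q$.

Forms on $K$ are defined using the continuous derivations $\partial/\partial T_i$, which preserve $O$. Every $d\log a$ is integral, since $a$ is a constant times a unit. Moreover $O/p=(\mathfrak o/p)\otimes_k\kappa$. Expanding in a $k$-basis and using the injectivity of $C^{-1}$ gives the following rule.

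$(*)$ *Let $\theta,\theta'$ be integral forms, and let $c\in\mathfrak o$ with $v(c^p)<1$. If $C^{-1}\theta\sim c^p\theta'$ over $O/p$, then $\theta/c$ is integral and $C^{-1}(\overline{\theta/c})\sim\overline{\theta'}$ over $\kappa$.*

For a field $F\supset\mathbb C_p$, the Merkurjev–Suslin theorem [MS] identifies $K_2(F)/q$ with $\operatorname{Br}(F)[q]$, once a primitive $q$-th root of unity is fixed. Let $\tilde\beta\in K_2$ denote a lift of $\beta$.

Call $\beta\in\operatorname{Br}K$ *critical* if its index divides $q$ and $v(d\log\tilde\beta)=1/2$. Its *form* $\omega\in\Omega^2_\kappa$ is the reduction of $\varpi^{-p}d\log\tilde\beta$. This is nonzero and independent of the lift. It is exact by $(*)$, since $d\log\tilde\beta\sim C^{-1}d\log\tilde\beta=0$ over $O/p$.

**Lemma 5.1.** *Let $\beta$ be critical, let $K'/K$ be a finite splitting field, and let $a\in K'$ be integral. Write $\Pi(Z)=N_{K'/K}(1-aZ)=\sum c_nZ^n$.*

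1. *If $q\nmid n$, then $\lambda\mid c_n$. If $0<n<q/p$, then $v(c_n)\ge3/2$.*
2. *There are $\tau_0,\dots,\tau_e\in\kappa$ with $C^{-1}(\tau_j\omega)\sim\tau_{j-1}\omega$, where $\tau_0=-\bar c_q$ and $\tau_1=\overline{c_{q/p}/\lambda}$.*

*Proof.* The element $\tilde\beta$ is divisible by $q$ in $K_2(K')$. By the projection formula, $\{\Pi\}\tilde\beta$ is divisible by $q$ in $K_3^M(K(Z))$. So $q^{-1}d\log\Pi\wedge d\log\tilde\beta$ is a sum of logarithmic forms. It is integral for the Gauss valuation and is fixed by $C^{-1}$ modulo $p$.

Put $g_n=\operatorname{Tr}a^n$ and $\theta_n=(g_n/q)\,d\log\tilde\beta$. Taking coefficients of $Z^n\,d\log Z$ shows that $\theta_n$ is integral and that $C^{-1}\theta_n\sim\theta_{pn}$ over $O/p$. In particular $v(g_n)\ge e-\frac12$.

Write $\Pi=\prod(1-a_nZ^n)$ with $a_n\in O$, so that $g_n=\sum_{m\mid n}m\,a_m^{n/m}$. We claim that $g_n\equiv na_n\pmod q$, and hence that $v(a_n)\ge e-v(n)-\frac12$. Indeed, by induction, a proper divisor $m$ with $j=e-v(m)\ge1$ contributes a term of valuation at least $e-j+2(j-\frac12)=e+j-1$. The other proper divisors contribute multiples of $q$.

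It follows that $\varpi^p\mid\theta_n$ when $q\mid n$. By $(*)$, $\varpi\mid\theta_n$ when $v(n)=e-1$, and then $\lambda\mid a_n$. When $v(n)\le e-2$ we have $v(a_n)\ge3/2$. This proves (1).

The same estimates give $g_q/q\equiv-c_q$ modulo $\mathfrak m$ and $pg_{q/p}/q\equiv-c_{q/p}$ modulo $p$. Applying $(*)$ successively to $\theta_{q/p},\dots,\theta_1$ proves (2). ∎

Taking $a=1$ shows that a critical class has index exactly $q$. Let $A$ be its division algebra, with valuation ring $O_A$ and residue ring $\Lambda=O_A/\mathfrak mO_A$.

**Proposition 5.2.**

1. *The map $\operatorname{Nrd}:O_A\to O/\lambda$ is a ring homomorphism, and $\overline{\operatorname{Nrd}a}=\bar a^q$.*
2. *Every element of reduced norm one has the form $1+\hbar a$, with $a\in O_A$ and $C^{-1}(\bar a^q\omega)\sim\bar a^q\omega$. In particular $O_A/\hbar$ is commutative.*
3. *If $N_1,N_2\in\Lambda^q$ and $dN_1\wedge dN_2\ne0$, then $\Lambda^q=\kappa^q(N_1,N_2)$ and $\omega\in\Lambda^q\,dN_1\wedge dN_2$.*

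*Proof.* Apply Lemma 5.1 to the maximal subfields of $A$. The middle coefficients of each reduced characteristic polynomial vanish modulo $\lambda$. So $\operatorname{Nrd}(1+a)\equiv1+\operatorname{Nrd}a$, and (1) follows.

Suppose that $a$ is a unit and $0\le v(c)<v(\hbar)$. Then $c_qc^q$ is the unique term of least valuation in $\Pi(c)-1$, so $\operatorname{Nrd}(1-ca)\ne1$. For any integral $a$, the residue of $(\Pi(\hbar)-1)/\hbar^q$ is $\tau_1-\tau_0$, and $\tau_0=\bar a^q$. This proves the first part of (2). Applying it to commutators proves the second.

The first equality in (3) follows from $[\Lambda:\kappa]\le q^2$. By Lemma 5.1(2), the Cartier operator can be applied $e$ times to $N\omega$, for every $N\in\Lambda^q$. In particular $N\omega$ is closed. So $\omega=\phi\,dN_1\wedge dN_2$, with $\phi=\sum_{i,j<p}\phi_{ij}^pN_1^iN_2^j$.

Each monomial multiple of $\phi_{ij}\,dN_1\wedge dN_2$ is the Cartier image of a monomial multiple of $\omega$, so the operator can be applied to it $e-1$ times. By induction $\phi_{ij}\in\kappa^{q/p}(N_1,N_2)$, and therefore $\phi\in\Lambda^q$. ∎

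We next construct the tails of the degenerate curve. Let $E(T)=1+T+\cdots$ be the Artin–Hasse exponential.

**Lemma 5.3.** *For $s\le3$, there is a smooth projective curve $C_s$ of genus $s$ over $\mathfrak o$, with supersingular reduction and the following property. The formal group $\hat J$ of its Jacobian has coordinates $\Delta_0,\dots,\Delta_{s-1}$ and homomorphisms $\chi_\zeta:\hat J\to\hat{\mathbb G}_m$, for $\zeta\in\mu_{p^s-1}$, with*
$$\chi_\zeta\equiv\prod_{j=0}^{s-1}\prod_{n\ge0}E\bigl(\zeta^{p^j}\rho^{\,p^{j+1-sn}}\Delta_j^{p^{sn}}\bigr)\pmod p.\tag{8}$$

*Proof.* We use the equivalence between formal groups and reduced Cartier modules [Z]. In this proof $F$ and $V$ denote Frobenius and Verschiebung. The module of $\hat{\mathbb G}_m$ is $W(\mathfrak o)$, where $(a_n)$ corresponds to the curve $\prod E(a_nT^{p^n})$.

Put $c=\rho^p$, $I=(p,c^{p^s})$ and $\mathbf a=\sum_nV^{sn}[c^{p^{-sn}}]$. Modulo $p$, the operator $F$ raises components to the $p$-th power. Hence $(F^s-V^s)\mathbf a\in W(I)$.

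Consider an element of $V^nW(I)$ with $n$-th component $b$. Let $j=j(n)$ be the remainder of $n$ modulo $s$, and put $t_n=b/c^{p^j}$. Then $t_n^{p^s}\in I$. This is clear if $I=(c^{p^s})$, and otherwise it follows from
$$v(c^{p^{s-1}})\le\frac34\cdot\frac{p^s}{p^s+1}\le1-p^{-s}.$$
The zeroth component of $F^j\mathbf a$ is $c^{p^j}$, and the next $s-1$ are divisible by $p$. So subtracting $V^n[t_n]F^j\mathbf a$ leaves an element of $V^{n+1}W(I)$. Iterating, we obtain
$$F^s\mathbf a=V^s\mathbf a+\sum_nV^n[t_n]F^{j(n)}\mathbf a.$$

Let $G$ be the formal group with $V$-basis $\gamma_0,\dots,\gamma_{s-1}$ and structure equations
$$F\gamma_j=\gamma_{j+1}\quad(j<s-1),\qquad F\gamma_{s-1}=V^s\gamma_0+\sum_nV^n[t_n]\gamma_{j(n)}.$$
The assignment $\gamma_j\mapsto F^j\mathbf a$ defines $\chi_1$. The equations are graded by $\mathbb Z/s$, so $W(\mathbb F_{p^s})$ acts on $G$, with $\zeta$ sending $\gamma_j$ to $[\zeta^{p^j}]\gamma_j$. In the coordinates $\sum\gamma_j(\Delta_j)$, the maps $\chi_\zeta=\chi_1\circ\zeta$ satisfy (8). The special fibre $G_k$ has a cyclic module with relation $F^s=V^s$. It is therefore supersingular, of height $2s$ and $a$-number one.

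It remains to realize $G$ by a curve. Let $\mathcal R$ be the ring of integers of a totally real field of degree $s$ in which $p$ is inert, and let $E_0$ be a supersingular elliptic curve. By Skolem–Noether, $G_k$ is the $p$-divisible group of an abelian variety $\mathcal R$-linearly isogenous to $E_0\otimes\mathcal R$. Its Lie algebra is free of rank one over $\mathcal R\otimes k$. Such a variety has an $\mathcal R$-linear polarization of degree prime to $p$, which lifts to every $\mathcal R$-linear deformation [R, §1].

The group $G$ is constant modulo a proper principal ideal containing $p$ and all the $t_n$. So the Serre–Tate theorem gives compatible polarized abelian schemes over the rings $\mathfrak o/p^n$, and hence one over $\mathfrak o$ with formal group $G$. After an isogeny of degree prime to $p$, the polarization is principal.

Since $s\le3$, the generic fibre is the Jacobian of a curve of compact type [OU]. The special fibre is not a product, being supersingular of $a$-number one. So the stable model of this curve is smooth. ∎

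Fix $C=C_s$ and a critical class $\beta$. Let $\Phi:C\to C^{(q)}$ be the relative Frobenius over $\mathfrak o/\lambda$.

If $D$ is an effective admissible divisor on $C_K$, then its closure modulo $\lambda$ equals $\Phi^*D_1$ for a unique relative divisor $D_1$. To see this, take $D=N_{K'/K}Q$, and choose an étale coordinate $z$ separating the geometric points of its reduction. A local equation is $N(z-z(Q))$, and by Lemma 5.1 this is a polynomial in $z^q$ modulo $\lambda$.

For an admissible function $f$ with divisor $D^+-D^-$, define
$$\nu(f)=[D_1^+-D_1^-]\in J^{(q)}(O/\lambda).$$
This point lies in $\ker\Phi^*$, which is finite and connected because the reduction of $C$ is supersingular. So it has $s$ formal coordinates, and we identify it with their vector.

The map $\nu$ is a homomorphism, and it kills reduced norms. Indeed, let $\sum a_i\otimes e_i$ be a section of $O_A\otimes\mathcal L$ with nonzero reduction, where $\mathcal L$ is a line bundle on $C$. Apply Proposition 5.2(1) over the completion of $K(C)$, which is a Gauss field. It gives
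$$\operatorname{Nrd}\Bigl(\sum a_i\otimes e_i\Bigr)\equiv\sum\operatorname{Nrd}(a_i)e_i^q\pmod\lambda,$$
so the corresponding divisor $D_1$ belongs to $|\mathcal L^{(q)}|$. Up to a constant, every nonzero element of $A\otimes K(C)$ is a ratio of two such sections.

Choose $P_1,\dots,P_s\in C(\mathfrak o)$ whose reductions are distinct and have nonspecial sum. Suppose that
$$\operatorname{div}f=\sum_j\bigl(N_{K_j/K}Q_j-qP_j\bigr),\tag{9}$$
where the $K_j\subset A$ are maximal subfields and $Q_j\in C(K_j)$ has the same reduction as $P_j$.

By Proposition 5.2(2), the ring $R_A=(\mathfrak o+\mathfrak mO_A)/\hbar\mathfrak mO_A$ is commutative. So the sum $\Delta=\sum[Q_j-P_j]$ is defined in $\hat J(R_A)$. The homomorphism $\operatorname{Nrd}:R_A\to O/\lambda$ is the $q$-th power on $\mathfrak o$, and it carries $Q_j$ to the point $(NQ_j)_1$. Therefore
$$\nu(f)=(\operatorname{Nrd}\Delta_0,\dots,\operatorname{Nrd}\Delta_{s-1}).\tag{10}$$

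**Proposition 5.4.** *Suppose that $f$ is admissible and that $\rho^q$ divides $\nu(f)$. Then the residue of $\rho^{-q}\nu(f)$ is $(0,\dots,0,N)$ with $N\in\Lambda^q$, and (3) holds for some $Y_j\in\Lambda^q$.*

*Suppose further that $A$ descends to $A'$ over a complete subfield $K'\supset\mathbb C_p$, over which $f$ is defined and admissible. Then $N^{1/q}$ lies in the residue field of $A'$.*

*Proof.* By Riemann–Roch, $\mathcal I_f(\sum P_j)$ has a nonzero section. After multiplying $f$ by its reduced norm, we may assume that $D=\operatorname{div}f+q\sum P_j$ is effective.

Over $\kappa$, the divisor $D_1$ is linearly equivalent to $\sum P_j^{(q)}$, and hence equal to it. So $D$ has degree $q$ in the residue disc of each $P_j$. Splitting fields have degree divisible by $q$, and those of degree $q$ embed in $A$. Thus (9) holds.

Lift the $\Delta_j$ to $\mathfrak mO_A$. By (10), $v(\Delta_j)\ge v(\rho)$. In the situation of the second assertion, all these choices can be made in $A'$.

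The element $\Upsilon_\zeta=\prod_j\chi_\zeta(Q_j-P_j)\in A$ has reduced norm $\chi_\zeta([\operatorname{div}f])=1$. So $\Upsilon_\zeta\equiv1\pmod\hbar$. Its image in $R_A$ is $\chi_\zeta(\Delta)$, which is given by (8), since $v(\hbar)<1$.

In (8), the factors with $j=s-1$ are congruent to 1 modulo $\hbar$. For each $j<s-1$, the argument with $n=0$ has strictly smallest valuation. By independence of the characters $\zeta^{p^j}$, it follows that $\hbar$ divides $\rho^{p^{j+1}}\Delta_j$.

For $j<s-1$, let $y_j$ be the residue of $\rho^{p^{j+1}}\Delta_j/\hbar$. Let $x$ be the residue of $\Delta_{s-1}/\rho$, and put $y_{s-1}=x+x^{p^s}$. Then
$$\overline{(\Upsilon_\zeta-1)/\hbar}=\sum_j\zeta^{p^j}y_j.\tag{11}$$
Apply Proposition 5.2(2) for every $\zeta$ and compare characters. This gives (3), with $N=x^q$ and $Y_j=y_j^q$. Finally, $v(\Delta_j)>v(\rho)$ for $j<s-1$, so (10) gives the stated residue. ∎

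A *datum* over a field $F\supset\mathbb C_p$ is a Brauer class $\beta$ of index dividing $q$, together with admissible functions $f_i\in F(C_{s_i})^*$ for $1\le i\le\ell$. Over a Gauss field, we say that it *reduces to* $(\omega;N_1,\dots,N_\ell)$ if $\beta$ is critical with form $\omega$, and each $\rho^{-q}\nu(f_i)$ is integral with residue $(0,\dots,0,N_i)$. If $dN_1\wedge dN_2\ne0$, the reduction is a system, by Propositions 5.2 and 5.4.

**Proposition 5.5.** *There is a datum over a Gauss field which reduces to a free system, and whose functions have divisors of the form (9), with a single subfield $K_j$ for each function.*

*Proof.* Start with a Gauss field in the variables $T_1,T_2$ and $2\ell q^2$ further variables. Let $A$ be the algebra of the symbol $\{1+\varpi^pT_1,T_2\}$. It is critical, with $\omega=dT_1\wedge d\log T_2$.

Write its standard generators as $1+\varpi^{p/q}u$ and $w$. Then $u$ and $w$ are units. Denoting their residues by the same letters, we have $u^q=T_1$ and $w^q=T_2$ in $\Lambda$. So $\Lambda=\kappa(u,w)$, and $\omega$ corresponds to $\eta=du\wedge d\log w$.

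The commutation rule gives
$$v(uw-wu)=\frac1{q-q/p}-\frac1{2q}=v(\hbar).$$
The residue of $(ab-ba)/\hbar$ is a biderivation of $\Lambda$. Evaluating it on $u,w$ shows that it equals $(d\bar a\wedge d\bar b)/\eta$, up to a factor in $k^*$.

Use the further variables as coefficients of generic elements $a_i,b_i$ in the basis $u^mw^n$. Put $\Upsilon_i=a_iwa_i^{-1}w^{-1}\,b_iub_i^{-1}u^{-1}$. Up to a factor in $k^*$, the residue of $(\Upsilon_i-1)/\hbar$ is
$$e_i=\bigl(d\log\bar a_i\wedge d\log w+d\log\bar b_i\wedge d\log u\bigr)/\eta.$$

Fix $i$, and put $s=s_i$. Rescale the coordinates on $\hat J$ by dividing $\Delta_j$ by $\hbar\rho^{-p^{j+1}}$. Choose $\zeta_1,\dots,\zeta_s$ reducing to a basis of $\mathbb F_{p^s}$. In the new coordinates, the functions $(\chi_{\zeta_m}-1)/\hbar$ are integral. By (11), they reduce to an étale additive endomorphism of $\mathbb A^s$. Inverting this map formally shows that the rescaled group law is integral and reduces to addition. In particular, the closed unit polydisc in these coordinates is a subgroup.

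Let $K_i\subset A$ be a maximal subfield containing $\Upsilon_i$. Its residue field is purely inseparable over $\kappa$. After a finite unramified extension of $K$, Hensel's lemma gives a $K_i$-point $\xi$ of the polydisc with
$$\chi_{\zeta_1}(\xi)=\Upsilon_i,\qquad\chi_{\zeta_m}(\xi)=1\quad(m>1).$$
The $q$ conjugates of $\xi$ have the same reduction, so their sum reduces to zero. The sum is killed by all the $\chi_{\zeta_m}$, so it is zero.

Write $\xi=\sum[Q_j-P_j]$ with $Q_j\in C(K_i)$. Then (9) defines a function $f_i$. By (10) and (11), its invariant is $N_i=x_i^q$, where $x_i+x_i^{p^s}\in k^*e_i$. Thus $x_i$ and $e_i$ have the same derivatives, up to a constant factor.

We check that $dx_1\wedge dx_2\ne0$, and that no nonzero $\kappa$-derivation sends all the $x_i$ into $\Lambda_1$. These are open conditions on the $a_i,b_i$, so we may specialize $e_1,\dots,e_5$ to
$$\frac1u,\quad\frac1{u+w},\quad\frac1{1+u},\quad\frac1{1+u+w},\quad\frac{-w}{u(1+w)}.$$
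The first two have independent differentials. Suppose that $\partial$ sends all five into $\Lambda_1$.

- For odd $p$, we have $\partial u\in u^2\Lambda_1\cap(1+u)^2\Lambda_1=0$, and likewise $\partial(u+w)=0$.
- For $p=2$, the elements $\partial u$, $\partial w$ and $\partial(uw)$ lie in $\Lambda_1$, which again forces $\partial=0$.

Finally, derivations in the coefficients of $a_i,b_i$ fix $\eta$ and the other $x_j$. They send $e_i\eta$ to $da\wedge d\log w+db\wedge d\log u$, with $a,b\in\Lambda$ arbitrary. These are all the exact forms, so the image of $\Psi$ contains $0\oplus B^\ell$. For $\kappa$-derivations, $\partial\eta=d\iota_\partial\eta$ also ranges over all exact forms. Hence the system is free. ∎

For $\gamma\in\mathbb Q$, let $K_\gamma$ be the completion of $K(t)$ for the Gauss valuation with $v(t)=\gamma$. After rescaling $t$, it is a Gauss field with residue field $\kappa(t)$.

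**Proposition 5.6.** *Let $\mathbf s$ be a free system over $\kappa$. If a datum over $K(t)$ reduces to $\mathbf s$ over one field $K_\gamma$, then it does so over all of them.*

*Proof.* We first express the condition through finitely many rational functions of $t$. For the form, use the coefficients of $\varpi^{-p}d\log\tilde\beta$ with respect to the $dT_j$ and $d\log t$.

For $\nu(f_i)$, regard $(D^+,D^-)$ as a point of a product of symmetric powers of $C_{s_i}$, embedded in projective space. Modulo $\lambda$, the pairs $(\Phi^*D_1^+,\Phi^*D_1^-)$ with $[D_1^+-D_1^-]\in\ker\Phi^*$ form a closed subscheme, because $\Phi^*$ is a proper monomorphism on divisors. The coordinates of $\nu$ are regular functions on this subscheme. On each standard affine chart, lift them to polynomials. This gives rational functions of $t$ which compute $\nu(f_i)$ whenever $\beta$ is critical and the chosen homogeneous coordinate has least valuation.

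For $R\in K(t)^*$, the function $\gamma\mapsto v_\gamma(R)$ is continuous and piecewise linear, with finitely many rational breakpoints. So the set $\Theta$ of those $\gamma$ at which the datum reduces to $\mathbf s$ is a finite union of intervals with rational or infinite endpoints. It is open, because having a given constant residue $\bar c$ means $v_\gamma(R-c)>0$.

Suppose that $\gamma$ is a finite endpoint. Replacing $t$ by $1/t$ if necessary, assume that all slightly larger values lie in $\Theta$. For each of the relevant functions, $R-c$ is then integral at $\gamma$, and its residue vanishes at $t=0$.

Hence $\beta$ is critical over $K_\gamma$. By Propositions 5.2 and 5.4, the datum reduces to a system over $\kappa(t)$ which is regular at $0$, with value $\mathbf s$. By Theorem 4.3 this system is constant. So $\gamma\in\Theta$, contradicting openness. ∎

## 6. Birational classification

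**Definition 6.1.** A moduli space $\mathcal M$ is a *stable retract* of $\mathcal M'$ if there are nonempty open sets $U\subset\mathcal M^s$ and $U'\subset\mathcal M'^s\times\mathbb A^m$, and morphisms $U\to U'\to U$ whose composite is the identity.

Stably birational spaces are stable retracts of each other. A stable retract of a point is called *retract rational*.

**Theorem 6.2.** *Let $p$ be a prime, and let $X$ be very general of genus $g\ge\max(15,3p+2)$. Let $\mathcal M=\mathcal M_{\alpha,L}$ have invariant $h$. Let $\mathcal M'$ be a moduli space of parabolic bundles with fixed determinant and invariant $h'$, on any curve of genus between $2$ and $g$. If $\mathcal M$ is a stable retract of $\mathcal M'$, then every power of $p$ dividing $h$ divides $h'$.*

We draw the consequences before giving the proof.

**Corollary 6.3.** *If $X$ is very general and $g\ge\max(15,3p+2)$ for some prime $p$ dividing $h$, then $\mathcal M_{\alpha,L}$ is not retract rational. In particular, it is not stably rational.*

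*Proof.* Take for $\mathcal M'$ the moduli space in rank one, which is a point. ∎

**Corollary 6.4.** *Let $X$ be very general of genus $g\ge\max(15,3r+2)$, and consider the spaces $\mathcal M_{\alpha,L}$ of rank at most $r$.*

1. *Two of them are stably birational if and only if they have the same invariant $h$.*
2. *Two of them are birational if and only if they have the same $h$ and the same dimension.*
3. *Rationality, stable rationality and retract rationality are each equivalent to $h=1$.*

*Proof.* Theorem 6.2 applies to every prime $p\le r$, in both directions. This gives necessity. Sufficiency follows from Hoffmann's theorem (1). ∎

*Remark.* On a single very general curve of genus 15, the spaces $\mathcal M_{2^a3^b,\mathcal O}$ are pairwise not stably birational. For $r=110$ and a very general curve of genus $g\ge35$, the space $\mathcal M_{r,L}$ is rational precisely when $d$ is prime to $110$.

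*Proof of Theorem 6.2.* We may assume that $p\mid h$. Let $q$ be the largest power of $p$ dividing $h$, and choose $U\to U'\to U$ as in Definition 6.1.

*Step 1: degenerating the curve.* Attach the generic fibres of $C_{s_1},\dots,C_{s_\ell}$ to a projective line, at points outside the residue discs of the $P_j$. The result is a stable curve of compact type and genus $g$ over $\mathbb C_p$. Choose a smoothing $\mathcal X$ over $\mathbb C_p[[\sigma]]$ whose moduli are algebraically independent.

For a field $F$, write $F\{\sigma\}=\bigcup_nF((\sigma^{1/n}))$. The field $\mathbb C_p\{\sigma\}$ is algebraically closed and has the cardinality of $\mathbb C$. Since $X$ is very general, some isomorphism $\mathbb C\cong\mathbb C_p\{\sigma\}$ carries $X$ to the generic fibre of $\mathcal X$. We use this as the ground field.

Write $L=L_1^q$, and trivialize $L$ rationally by the $q$-th power of a rational section of $L_1$. By §3, an $F$-point of $\mathcal M^s$ and a rational basis of its $\mathcal B$-bundle give a pair $(\beta,f)$. Here $\beta$ is the $p$-primary part of $[\mathcal B]$, and $f\in F(X)^*$ is the determinant. The index of $\beta$ divides $q$, and $f$ is admissible.

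Suppose that $F$ carries an extension of the $\sigma$-adic valuation with value group $\mathbb Q$ and residue field $F_0$. Taking leading coefficients in $\sigma$ gives a class $\beta_0$ over $F_0$, and a function $f_i$ on each tail. We claim that these form a datum.

All finite extensions of the henselization of $F$ are unramified. So the index of $\beta_0$ divides $q$, and norms of points over splitting fields specialize to divisors of the same kind. Thus $\operatorname{div}f_i$ is admissible away from the node. Its multiplicity at the node is minus the degree of the rest, so it is a multiple of the index as well.

*Step 2: constructing a point.* Let $K$, $A$ and the $f_i$ be as in Proposition 5.5, with free system $\mathbf s$. Put $\mathbb K=K\{\sigma\}$.

Extend the points $P_j$ of each tail to sections of $\mathcal X$. Let the points $Q_j$ in (9) vary in the Weil restrictions of $\mathcal X$. The class of the sum of the divisors (9) defines a map to the Jacobian of $\mathcal X$. This map is smooth at the given point, because the trace is surjective and $\sum Q_j$ is reduced and nonspecial on each tail. By Hensel's lemma, the sum lifts to a principal admissible divisor. Its equation $f$ restricts to a constant multiple of $f_i$ on each tail.

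The $A$-bundle
$$(\mathcal I_f\otimes L_1)\oplus(A\otimes\mathcal O)^{r/q-1}$$
on $X_{\mathbb K}$ has determinant $L$, and its obvious rational basis has determinant $f$. It admits flags of the required type, since $q$ divides the multiplicities.

The stack of such objects is smooth and geometrically irreducible, and $\mathbb K$ is henselian. So in a smooth chart through our object, every $\sigma$-adic neighbourhood is Zariski dense. A sufficiently small move does not change the leading coefficients of $f$. We obtain a point $u\in U(\mathbb K)$, with a basis, whose datum reduces to $\mathbf s$.

**Claim 6.5.** *Every point $u'\in U(\mathbb K)$ linked to $u$ satisfies*
$$\operatorname{td}(u')\ge(\ell-2)(p^2-1)q^2/p^2.$$
*The same holds after any finite unramified extension of $K$.*

*Proof.* Freeness persists under such extensions, so it suffices to treat $K$.

Choose a rational basis along the linking curve. By the Chinese remainder theorem, we may require it to restrict to the given basis at $t=0$, and to a basis over the field of definition of $u'$ at $t=\infty$. This gives a pair $(\beta,f)$ over $\mathbb K(t)$. Write $\tilde\beta$ as a finite sum of symbols.

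For $\epsilon\in\mathbb Q$, consider the $\sigma$-adic Gauss valuation in the variable $t/\sigma^\epsilon$. By Step 1 it gives a datum $\mathbf d_\epsilon$ over $K(t)$. For large $\epsilon$ this is the constant datum of $u$, and for very negative $\epsilon$ it is that of $u'$.

The Newton polygons of $f$ and of the entries of the symbols have finitely many breakpoints. Between two of them, all leading coefficients are fixed monomials in $t$. These monomials are the leading terms at $t=\infty$ of the datum at the larger breakpoint, and the leading terms at $t=0$ of the datum at the smaller one.

Two data with the same leading monomials at $t=0$ have the same reduction over $K_\gamma$ for $\gamma\gg0$. Indeed, their forms $d\log\tilde\beta$ differ by $O(t)$, and their divisors agree modulo $\lambda$. The same holds at $t=\infty$ for $\gamma\ll0$. Applying Proposition 5.6 successively, we find that every $\mathbf d_\epsilon$ reduces to $\mathbf s$. Hence so does the datum of $u'$.

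By Step 1, this datum is defined over the $\sigma$-adic residue field of the field of definition of $u'$. Let $K'$ be the closure of that residue field in $K$, and let $\kappa'$ be its $p$-adic residue field. Then $\operatorname{trdeg}_k\kappa'\le\operatorname{td}(u')$.

By Proposition 5.4, all the $x_i$ lie in the residue field of a division algebra of degree $q$ over $K'$. This field has degree at most $q^2$ over $\kappa'$. Lemma 4.2 gives the claim. ∎

*Step 3: conclusion.* Suppose that $q\nmid h'$. Consider the Brauer class of the image of $u$ in $U'$, an element of $\operatorname{Br}\mathbb K=\operatorname{Br}K$. Its prime-to-$p$ part is split by an extension of $K$ of degree prime to $p$. Such an extension is unramified, because the value group is divisible. After making it, the index of the class divides $q/p$.

By Proposition 3.1, the image of $u$ is linked in $U'$ to a point of transcendence degree at most $(g+2)q^2/p^2$. Map the linking curve back to $U$. Claim 6.5 then gives $(\ell-2)(p^2-1)\le g+2$, contradicting (2). ∎

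*Remark.* One would like the classification in every genus and on every curve. We have not obtained it: the theorem says nothing about special curves, or about primes with $g<\max(15,3p+2)$. This argument cannot give a genus bound independent of $p$, since Lemma 4.4 at $z=2$ already requires $\ell\ge2p$.
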